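# The critical exponent for small cancellation over Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coulon and Gruber proved that a non-cyclic $C'(1/6)$ group whose relators are not proper powers and contain no $p$-th powers has an infinite quotient of exponent $n$ for every odd $n\ge n_p$. We determine the critical exponent: for all large $p$ it is $6p$. We also extend the theorem to the non-metric condition $C(7)$, where the critical exponent is $12p$. Both bounds hold for graphical presentations. The main tool is a homological criterion for uniform acylindricity that needs no small cancellation. It also shows that random triangular Burnside groups are infinite at every density below $1/2$, answering a question of Gruber and Mackay.

## 1. Results

Let $\Gamma$ be a graph labelled by $S\sqcup S^{-1}$, in which the edges leaving any vertex have distinct labels. Let
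$$G(\Gamma)=\langle S\mid \text{labels of closed paths in }\Gamma\rangle .$$
All maps of labelled graphs preserve labels. A *piece* is a word labelling two paths that are not related by an automorphism of $\Gamma$. We consider three conditions, where $p\ge2$.

- $C'(1/6)$: every piece on a simple closed path $\gamma$ is shorter than $|\gamma|/6$.
- $C(7)$: no simple closed path is a concatenation of fewer than $7$ pieces. This is weaker than $C'(1/6)$.
- $P(p,n)$: if $w$ is cyclically reduced and $w^p$ labels a path, then $w^n$ labels a closed path.

Classical presentations correspond to disjoint unions of cycles. Call one *$p$-power-free* if no relator is a proper power and no cyclic permutation of a relator contains a $p$-th power.

A $p$-power-free $C(7)$ presentation satisfies $P(p,1)$, and hence $P(p,n)$ for all $n$. Indeed, a path labelled $w^p$ must cover a whole cycle. If $w$ were not closed there, then $w^{p-1}$ and $w$ would be two pieces covering that cycle.

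We write $G^n$ for the subgroup of $G$ generated by all $n$-th powers.

### Previous results

Coulon and Gruber [CG, Theorems 1.6 and 2.4] proved the conclusions of Theorem A below for $C'(1/6)$ graphs and odd $n\ge n_p$. They do not estimate $n_p$; the choice of constants in their proof makes it at least of order $p^6$. Under $P(p,1)$, Coulon's work [C2] extends the infiniteness statement to large even $n$.

For $C(7)$ graphs, Gruber [Gr] proved that the components embed in the Cayley graph of $G(\Gamma)$. Gruber and Sisto [GS] proved that the coned-off Cayley graph is hyperbolic. I know of no previous result on periodic quotients of these groups with a uniform exponent.

Gruber and Mackay [GM] proved that random triangular groups of density less than $(11-\sqrt{41})/12\approx0.383$ have infinite $n$-periodic quotients for large $n$. They asked whether this holds up to density $1/2$ [GM, Question 1.6].

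### New results

**Theorem A.** *There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$ be odd, let $\Gamma$ satisfy $P(p,n)$, and suppose that $G=G(\Gamma)$ is not virtually cyclic. Assume that either*

*(a) $\Gamma$ satisfies $C'(1/6)$ and $n\ge 6p$, or*

*(b) $\Gamma$ satisfies $C(7)$ and $n\ge 12p$.*

*Then $G/G^n$ is infinite, and every component of $\Gamma$ embeds in $\mathrm{Cay}(G/G^n,S)$. If $S$ is finite and $\Gamma$ is a countable union of finite components, then $\Gamma$ embeds and coarsely embeds in this Cayley graph.*

Both constants are optimal.

**Theorem B.** *Let $n$ be sufficiently large and coprime to $6$. If $n<6p$, there is a non-cyclic group $G$ with a finite, two-generator, $p$-power-free classical $C'(1/6)$ presentation such that $G/G^n$ is trivial. If $n<12p$, the same holds with $C(7)$ in place of $C'(1/6)$.*

Thus, for large $p$, the largest odd exponent at which the Coulon–Gruber theorem fails is exactly $6p-1$. For $C(7)$ it is exactly $12p-1$.

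The next theorem covers exponents of both parities.

**Theorem C.** *In each of the following cases, $G/G^n$ is infinite for every $n\ge n_1$.*

1. *$G$ is not cyclic and has a presentation, finite or not, with aspherical presentation complex, relators of length at most $C$, and $\mathrm{Area}(u)\le C|u|$ for all null words $u$. Here $n_1$ depends only on $C$.*
2. *$G$ is a random triangular group of density $d\le d_0<1/2$, in the model of [GM]. Here $n_1$ depends only on $d_0$, and the conclusion holds asymptotically almost surely.*
3. *$G=G(\Gamma)$ is not cyclic, and $\Gamma$ satisfies $C(7)$ and $P(p,1)$. Here $n_1$ depends only on $p$.*

We do not compute $n_0$, and we do not treat the free product version of [CG].

### Quoted results

An action is *$(r,L,N)$-acylindrical* if, whenever $d(x,y)\ge L$, at most $N$ elements move both $x$ and $y$ by at most $r$. Let $G$ act on a $\delta$-hyperbolic graph.

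**(Q1)** (A special case of [CG, Proposition 4.1], based on [C1].) Given $\delta,L,N$, there is $N_1$ such that the following holds for odd $n\ge N_1$. Suppose that the action is non-elementary and $(100\delta,L,N)$-acylindrical, that $g^n=1$ for every non-loxodromic $g$, and that no loxodromic element normalizes a non-trivial finite subgroup. Then $G/G^n$ is infinite, and no non-trivial element of $G^n$ moves a point by at most $2$.

**(Q2)** ([GM, Theorem 1.4], based on [CG] and [C2].) Suppose that the action is non-elementary and $(800\delta,L,N)$-acylindrical, and that every non-trivial element is loxodromic. Then $G/G^n$ is infinite for all $n\ge n_1(\delta,L,N)$.

**(Q3)** ([Os, Theorem 1.1].) If the action is acylindrical, then orbits are bounded, or $G$ is virtually cyclic, or the action is non-elementary.

As in [CG], we reach the periodic quotient through an acylindrical action. To remove the dependence on $p$, we first impose $w^n=1$ for all $w$ such that $w^8$ can be read on $\Gamma$. The enlarged presentation need not satisfy $C'(1/6)$, or even $C(6)$ in case (b), so we need a new criterion for acylindricity.

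## 2. A criterion for uniform acylindricity

Let $X$ be a Cayley graph of a group $G$, with oriented edge set $G\times S$. We identify paths with integral $1$-chains, and $H_1$ of a graph with its group of cycles.

Let $\mathcal A$ be a $G$-equivariant family of connected subgraphs covering $X$, called *relators*. Suppose we are given an equivariant choice of subgroups $Z_A\le H_1(A)$. We assume that $Z_A=H_1(A)$ for all $A$, or that $G$ is torsion-free.

A *segment* is a path in one relator that uses no edge twice. Let $\dot X$ be the graph on $G$ in which two vertices are adjacent if they lie in a common relator. Its metric $d(x,y)$ is the least number of segments needed to join $x$ to $y$.

For an integer $C\ge1$, call the family *$C$-admissible* if the following hold.

- **(A1)** $H_1(X)=\bigoplus_A Z_A$. We write $z=\sum z_A$ and $\|z\|=\#\{A:z_A\ne0\}$.
- **(A2)** If $z$ is a closed path made of $k$ segments, then $\|z\|\le Ck$, and every coefficient of every $z_A$ has absolute value at most $Ck$.
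- **(A3)** $\dot X$ is $C$-hyperbolic.
- **(A4)** If $g$ has infinite order, no relator contains more than $C$ vertices of a $\langle g\rangle$-orbit.

By (A4), an element of infinite order stabilizes no relator.

**Theorem 2.1.** *For all $C$ and $r$ there are $L$ and $N$ such that, for every $C$-admissible family, the action of $G$ on $\dot X$ is $(r,L,N)$-acylindrical. Every element of infinite order is loxodromic.*

Let $\lambda(g)$ be the stable translation length of $g$ on $\dot X$. We use three standard facts of hyperbolic geometry, in which $\Delta$ is an integer depending only on $C$.

- **(H1)** The displacement of an isometry on a geodesic $[x,y]$ exceeds the larger of its displacements at $x$ and $y$ by at most $\Delta$.
- **(H2)** A middle vertex of $[x,gx]$ is moved by $g$ at most $\lambda(g)+\Delta$.
- **(H3)** Let $L=d(x,y)$ and $f(z)=\frac12(d(x,z)-d(y,z)+L)$. If $h$ moves $x$ and $y$ by at most $\rho$, then $|f(hz)-f(z)|\le\rho$ for all $z$. Moreover, for one choice of sign,
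$$\pm\bigl(f(hz)-f(z)\bigr)\ge\lambda(h)-\Delta\qquad\text{whenever }\rho\le f(z)\le L-\rho .$$

For the last inequality, approximate $x,y,h^{-1}x,h^{-1}y,z$ by a tree. Up to bounded error, $f(hz)-f(z)$ is constant in the stated range, and equals $\pm d(z,hz)$ at the midpoint of $[x,y]$.

### Elements of finite order

**Lemma 2.2.** *A non-trivial element $g$ of finite order stabilizes exactly one relator $A_g$, and $d(x,A_g)\le4C\,d(x,gx)$ for every vertex $x$. No element of infinite order normalizes a non-trivial finite subgroup. If $G$ is finite, it stabilizes a relator.*

*Proof.* Let $g$ have order $m$ and put $\Sigma=1+g+\dots+g^{m-1}$. If $\sigma$ is a path from a vertex $x$ to $gx$, then
$$\Sigma\sigma\ne\Sigma e\quad\text{for every }e\in H_1(X).\tag{1}$$
Otherwise $\sigma$ and $e$ would have the same image in $H_1(X/\langle g\rangle)$. But the covering homomorphism $H_1(X/\langle g\rangle)\to\langle g\rangle$ sends these images to $g$ and to $1$.

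Suppose that $g$ stabilizes $A\ne B$. Take a path $\sigma_A\subset A$ from $x$ to $gx$, a path $\sigma_B\subset B$ from $y$ to $gy$, and a path $\eta$ from $x$ to $y$. The cycle $e=\sigma_A+g\eta-\sigma_B-\eta$ satisfies $\Sigma e=\Sigma\sigma_A-\Sigma\sigma_B$. Taking $A$-components gives $\Sigma e_A=\Sigma\sigma_A$, contrary to (1). This proves uniqueness.

If $m$ is prime and $g$ stabilizes no relator, then $\langle g\rangle$ permutes the relators freely. The invariant cycle $\Sigma\sigma$ then has the form $\Sigma e$, contrary to (1). In general $g$ commutes with a power of prime order, and so stabilizes the unique relator of that power. This proves existence. It also follows that $\langle g\rangle$ permutes the relators other than $A=A_g$ freely.

Now choose $\sigma$ with $r=d(x,gx)$ segments. By (A2),
$$\Sigma\sigma=z_A+\Sigma e,\qquad z_A\in H_1(A),\quad \|e\|\le Cr .$$
The $g$-invariant function $d(\cdot,A)$ takes at most two values on each relator, and they are consecutive. So it omits some integer $t\in[1,2Cr+1]$ on all relators occurring in $e$. If $d(x,A)>4Cr$, then $\sigma$ lies above level $t$. Restricting the equation to the edges above level $t$ then contradicts (1).

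If an element of infinite order normalized a finite subgroup containing $g$, a non-zero power of it would commute with $g$. That power would stabilize $A_g$, which is impossible.

Finally let $G\ne1$ be finite. An orbit of relators with stabilizers of order $s\ge2$ accounts for $|G|-|G|/s\ge|G|/2$ of the $|G|-1$ non-trivial elements. So there is exactly one such orbit, and $s=|G|$. ∎

### Elements of infinite order

**Lemma 2.3.** *There is $\varepsilon=\varepsilon(C)>0$ such that $\lambda(g)\ge\varepsilon$ for every $g$ of infinite order.*

*Proof.* Put $D=1+2\Delta$. Suppose that $d(x,gx)\le D$ and $d(x,g^kx)\le D$, where $k\ge1$. We first bound $k$.

Take paths $\sigma$ and $\tau$ from $x$ to $gx$ and to $g^kx$, each with at most $D$ segments. Put
$$e=\tau-(1+g+\dots+g^{k-1})\sigma,\qquad c=(1-g)e=\tau+g^k\sigma-g\tau-\sigma .$$
Then $c$ is a closed path with at most $4D$ segments. Since $\langle g\rangle$ permutes the relators freely, $e_A=\sum_{i\ge0}g^ic_{g^{-i}A}$. Denoting images in $X/\langle g\rangle$ by bars, we see that $\bar\tau$ is a linear combination of $\bar\sigma$ and the cycles $\bar c_B$.

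There are at most $s=4CD+1$ of these vectors. By (A2) and (A4), their coefficients and those of $\bar\tau$ are integers of absolute value at most $4C^2D$. Choose among them a basis of their rational span. By Cramer's rule, the coordinates of $\bar\tau$ in this basis have absolute value at most $K=s!\,(4C^2D)^s$.

The covering homomorphism $H_1(X/\langle g\rangle;\mathbb Q)\to\mathbb Q$ sends $\bar\tau$ to $k$, $\bar\sigma$ to $1$, and each $\bar c_B$ to $0$. Hence $k\le K$.

Now put $k=K+1$ and suppose that $\lambda(g)<1/k$. By (H2), $g^k$ moves some vertex $y$ by at most $1+\Delta$. It moves $gy$ by the same amount. By (H1) and (H2), a middle vertex of $[y,gy]$ is moved at most $D$ by both $g^k$ and $g$. This contradicts the bound just proved. ∎

### Proof of Theorem 2.1

By (H1), after increasing $r$ to a larger integer, it suffices to treat vertices $x,y$ with $d(x,y)$ exactly $L$. Choose an integer $k$ with $k\varepsilon-\Delta>2r$, and put
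$$\rho=2rk,\qquad B=4Cr+2r,\qquad L=6\rho(2B+1).$$

Let $P$ be a finite set of elements moving $x$ and $y$ by at most $r$. For distinct $g,g'\in P$, the element $g'g^{-1}$ moves $x$ and $y$ by at most $2r$. Since $L>16Cr+1$, it has infinite order by Lemma 2.2. Consequently:

$$\text{for any relators }A,A',\text{ at most one }g\in P\text{ satisfies }gA=A'.\tag{2}$$

We shall pass to subsets of $P$ several times. Each time, the size of the old set is bounded in terms of $C$, $r$ and the size of the new set. So it suffices to bound the last set.

**Step 1: removing common cells.** Let $\gamma$ be a path from $x$ to $y$ with $L$ segments. For $g\in P$, choose paths $\alpha_g$ from $x$ to $gx$ and $\beta_g$ from $y$ to $gy$, each with at most $r$ segments. The cycle
$$c_g=g\gamma-\gamma+\alpha_g-\beta_g$$
satisfies $\|c_g\|\le s:=C(2L+2r)$.

Call the non-zero components $z_A$ of a cycle $z$ its *cells*. The sunflower lemma [ER] says that a sufficiently large family of sets of bounded size has a large subfamily in which all pairwise intersections are equal. Applying it twice, we may assume that there are sets $U,V$ such that, for all distinct $g,g'\in P$:

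- the common cells of $c_g$ and $c_{g'}$ are those in $U$;
- the common cells of $g^{-1}c_g$ and $g'^{-1}c_{g'}$ are those in $V$.

By (2), after discarding at most $s^2$ elements we have $U\cap gV=\emptyset$ for all $g\in P$.

Let $u$ and $v$ be the sums of the cells in $U$ and in $V$. Put $\phi=\gamma+u$ and $\psi=\gamma-v$. The remaining cells of $c_g$ have sum
$$e_g=c_g-u-gv=g\psi-\phi+\alpha_g-\beta_g.\tag{3}$$
For $g\ne g'$, the cycles $e_g$ and $e_{g'}$ have no common cell. Neither do $g^{-1}e_g$ and $g'^{-1}e_{g'}$.

**Step 2: all but boundedly many $g$ satisfy $\|e_g\|\le4Cr$.** The point is that this bound does not involve $L$.

Let $P_1=\{g\in P:\|e_g\|>4Cr\}$ and $m=2CL+2s+1$. Suppose that $|P_1|>4m^2s^2$. Choose $g_1,\dots,g_{2m}\in P_1$ independently and uniformly. Put $h_0=1$ and
$$h_t=h_{t-1}g_{2t-1}g_{2t}^{-1},\qquad E_{2t-1}=h_{t-1}e_{g_{2t-1}},\qquad E_{2t}=h_te_{g_{2t}} .$$
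By (3), the alternating sum telescopes:
$$z:=\sum_{t=1}^m(E_{2t-1}-E_{2t})=(h_m\gamma-\gamma+\alpha-\beta)+h_mu-u .$$
Here $\alpha$ is a path from $x$ to $h_mx$ and $\beta$ is a path from $y$ to $h_my$, each with at most $2mr$ segments. Therefore
$$\|z\|\le C(2L+4mr)+2s<m(4Cr+1).\tag{4}$$

Let $j\ge i+2$, and fix all variables except $g_{i+1}$. Then $E_i$ is fixed, and $E_j=h\,g_{i+1}^{\pm1}E'$ with $h$ and $E'$ fixed. By (2), the probability that some relator occurs in both $E_i$ and $E_j$ is at most $s^2/|P_1|$. The probability that $g_i=g_{i+1}$ is $1/|P_1|$. Hence there is a choice for which none of these events occurs.

For this choice, each relator occurs in at most two of the $E_i$. If it occurs in two, they are consecutive and enter $z$ with opposite signs. Consecutive $E_i$ have no common cell, by Step 1 and the identity $h_{t-1}g_{2t-1}=h_tg_{2t}$. So every relator occurring in some $E_i$ occurs in $z$. Thus
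$$\|z\|\ge\tfrac12\sum\|E_i\|\ge m(4Cr+1),$$
contrary to (4). Hence $|P_1|\le4m^2s^2$, and we discard $P_1$.

**Step 3: counting crossings.** By (3), each $g\psi-\phi$ is now supported on at most $B$ relators. Let $f$ be as in (H3), and give each edge of $X$ the value of $f$ at its initial vertex. On any relator, $f$ varies by at most $1$.

Divide $[0,L]$ into $2B+1$ intervals of length $6\rho$. For each $g$, its $B$ relators miss one of these intervals. Passing to a subset, we may assume that it is always the same interval $I=[a-3\rho,a+3\rho]$. Thus $g\psi=\phi$ on all edges $e$ with $f(e)\in I$.

Let $Z$ be the support of $\phi$, and put $Z_0=\{e\in Z:|f(e)-a|\le2r\}$. This finite set is non-empty, because $\partial\phi=y-x$. Let $\chi$ be the indicator function of $\{f\ge a\}$, and put
$$\nu(g)=\sum_{e\in\operatorname{supp}\psi}\chi(ge).$$
Take distinct $g,g'\in P$ and let $h=g'g^{-1}$. Since $h$ changes $f$ by at most $2r$,
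$$\nu(g')-\nu(g)=\sum_{e\in Z_0}\bigl(\chi(he)-\chi(e)\bigr).\tag{5}$$

If $f(e)$ and $f(he)$ lie in $I$, then $\phi(e)=\psi(g^{-1}e)=\phi(he)$. So for $|f(e)-a|\le\rho$ and $|j|\le k$, we have $e\in Z$ if and only if $h^je\in Z$. Telescoping (5) therefore gives
$$k\bigl(\nu(g')-\nu(g)\bigr)=\sum_{e\in Z}\bigl(\chi(h^ke)-\chi(e)\bigr).\tag{6}$$

By (H3) and Lemma 2.3, on the edges with $|f(e)-a|\le2\rho$ the difference $f(h^ke)-f(e)$ has constant sign and absolute value greater than $2r$. Hence all non-zero terms in (6) have the same sign. Moreover, for each $e\in Z_0$, the term at $e$ or the term at $h^{-k}e$ is non-zero. Together with (5), this gives
$$\frac{|Z_0|}{2k}\le|\nu(g')-\nu(g)|\le|Z_0|.$$
This holds for all distinct $g,g'\in P$, so $|P|\le2k+1$. ∎

### Proof of Theorem C(1) and C(2)

In case (1), $G$ is torsion-free, since it has a two-dimensional classifying space. Take as relators the boundaries of the $2$-cells of the Cayley complex, with $Z_A$ generated by the boundary cycle. Add all single edges, with $Z_A=0$.

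Asphericity gives (A1). The isoperimetric inequality gives (A2), and also (A3) by [BH, III.H.2.9]. The bound on the length of relators gives (A4). All constants depend only on $C$. Now apply Theorem 2.1, (Q3) and (Q2).

In case (2), fix $d'\in(d_0,1/2)$. Asymptotically almost surely, the presentation complex is aspherical and $G$ is not cyclic [Ol, V.d], [ALS]. Also $\mathrm{Area}(u)\le|u|/(3-6d')$ for all null words $u$ [GM, Theorem 2.1]. So case (1) applies. ∎

## 3. Adjoining the visible powers

Let $\Gamma,p,n$ be as in Theorem A. Delete isolated vertices and keep one component of each isomorphism type. For each generator that does not occur, add an isolated edge with that label. This does not affect the hypotheses or the group.

A word is *readable* if it labels a path in $\Gamma$. A *$w$-word* is a subword of some $w^j$ with $j\in\mathbb Z$. A word is *primitive* if it is not a proper power. We use the Fine–Wilf theorem [FW]: if $v,w$ are primitive and $v^\infty,w^\infty$ have a common prefix of length $|v|+|w|$, then $v=w$.

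Consider the primitive cyclically reduced words $w$ such that $w^8$ is readable but $w^n$ labels no closed path in $\Gamma$. Let $\mathcal W$ contain one of them from each class under cyclic permutation and inversion. Let $P_w$ be a cycle labelled $w^n$, and put
$$\Gamma^+=\Gamma\sqcup\bigsqcup_{w\in\mathcal W}P_w,\qquad G^+=G(\Gamma^+).$$
Then $G^+/(G^+)^n=G/G^n$. We call the components of $\Gamma$ *old* and the cycles $P_w$ *new*. No two components of $\Gamma^+$ are isomorphic.

**Lemma 3.1.** *For $w\in\mathcal W$ the following hold.*

1. *A readable $w$-word has length less than $p|w|$.*
2. *A readable $w$-word is a piece of $\Gamma$, or a product $u'u''$ of two pieces of $\Gamma$ with $|u''|\le|u'|/5$.*
3. *A piece of $\Gamma^+$ read on $P_w$ has length less than $p|w|$.*

*Moreover:*

4. *If $v$ is cyclically reduced and $v^8$ labels a path in $\Gamma^+$, then $v^n=1$ in $G^+$.*

*Proof.* (1) Otherwise the $p$-th power of a cyclic permutation of $w^{\pm1}$ is readable. By $P(p,n)$, the word $w^n$ would then label a closed path in $\Gamma$.

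(2) Suppose that $u'u''$ is a readable $w$-word with $|u''|=|w|$. Then $u'$ is read twice along it, with shift $|w|$. An automorphism relating these two paths would make all powers of $w$ readable, contrary to (1). So $u'$ is a piece.

Since $w^8$ is readable, it follows that every $w$-word of length at most $6|w|$ is a piece. For a longer readable $w$-word, split off its last $|w|$ letters.

(3) Such a piece $u$ is also read at a place not related to the given one by an automorphism. If that place is in $\Gamma$, apply (1). If it is in $P_v$, where $v=w$ is allowed, then Fine–Wilf gives $|u|<|v|+|w|$. When $|v|\le|w|$, this is enough. When $|v|>|w|$, the word $u$ is a subword of $v^{\pm3}$. It is then readable, and (1) applies.

(4) We may assume that $v$ is primitive. If $v^8$ is readable, the claim holds by construction. Suppose instead that $v^8$ is read on $P_w$. If $v$ is a cyclic permutation of $w^{\pm1}$, we are done. Otherwise $8|v|<|v|+|w|$, so $v^8$ is a subword of $w^{\pm3}$ and is readable. ∎

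We now assign angles, as in the weight test of Gersten and Pride. Put
$$\theta=3\pi/10\ \text{ in case (a)},\qquad \theta=4\pi/25\ \text{ in case (b)}.$$
Consider a triangle whose vertices are marked old or new. Give each new vertex the angle $\theta$, and share the rest of $\pi$ equally among the old vertices, if there are any. An old vertex thus gets
$$\pi/3,\qquad(\pi-\theta)/2,\qquad\pi-2\theta$$
when $0$, $1$ or $2$ of the other vertices are new. Every angle exceeds $\pi/7$, and every triangle has angle sum at most $\pi$.

A *side* is a path in $\Gamma^+$ together with a component called its *neighbour*. If the path is non-trivial, we require its label to be read in the neighbour at a place not related to it by an automorphism.

Suppose a closed path is cut into sides. Each corner involves three components: the one containing the path, and the neighbours of the two adjacent sides. We give the corner the angle of the first of these in the corresponding triangle.

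**Lemma 3.2.** *If a non-trivial cyclically reduced closed path in $\Gamma^+$ is cut into sides, then there are at least four sides, and the angles sum to at least $2\pi+\pi/75$.*

*Proof.* In a new component there are more than $n/p$ sides, by Lemma 3.1(3). The angle sum is then at least $7\theta=2.1\pi$ in case (a), and at least $13\theta=2.08\pi$ in case (b).

In an old component, let $i$ sides have old neighbours and $j$ sides have new neighbours. Read from a corner, the path contains a simple closed subpath. Applying Lemma 3.1(2) on this subpath gives $i+2j\ge7$, so $i+j\ge4$.

In case (a) it also gives $i/6+j/5>1$. All angles are at least $\pi/3$, so we are done if $i+j\ge7$. Otherwise $i+j=6$ and $j\ge1$. The sum is then at least $4\pi/3+2\cdot7\pi/20=61\pi/30$.

In case (b), let $2t$ be the number of corners between an old and a new neighbour. Since $\pi-2\theta\ge2\pi/3$, the sum is
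$$(i-t)\frac\pi3+(j-t)(\pi-2\theta)+t(\pi-\theta)\ \ge\ (i+2j)\frac\pi3-t\theta .$$
For $t\le2$, the right side is at least $7\pi/3-8\pi/25=151\pi/75$. For $t\ge3$, the left side is at least $3(\pi-\theta)=2.52\pi$. ∎

## 4. The enlarged presentation is admissible

Let $X=\mathrm{Cay}(G^+,S)$. A *relator* is a map from a component of $\Gamma^+$ to $X$, taken up to automorphisms of the component.

A *$k$-gon* is a closed path $\omega_1\cdots\omega_k$ in $X$, with each $\omega_j$ lifted to a relator. A *filling* of it is a map to $X$ from a disc with holes. The outer boundary must be the $k$-gon, and the boundary of each hole must be lifted to a closed path in a relator. Fillings exist, because such closed paths normally generate $\pi_1X$.

**Reduction.** We use a topological form of the usual merging of faces in graphical diagrams (compare [Gr]).

First make each $\omega_j$ reduced and each hole boundary cyclically reduced. Fill in the holes whose boundary has become trivial. Then make the map transverse to the midpoints of edges. Their preimage consists of circles and arcs, and we call the arcs *strands*.

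Each end of a strand determines an edge of $\Gamma^+$. Suppose that a strand joins a hole to a different hole or to some $\omega_j$, and that its two edges are related by an automorphism. Then the two relators are equal. Cutting along the strand merges the hole with the other hole, or absorbs it into $\omega_j$.

Repeat these operations. The number of holes decreases with each cut, so we reach a *reduced* filling. The relator of each $\omega_j$, and the endpoints of its lift, do not change.

**Triangulation.** Take a reduced filling with $m$ holes, where $2m+k\ge3$. Collapse each hole and each $\omega_j$ to a point, keeping short intervals between consecutive $\omega_j$. This gives a polygon with $k$ boundary vertices and $m$ interior vertices.

The strands become essential arcs, because the boundary paths are reduced. Group parallel strands into *bundles*. Extend the resulting arc system to a triangulation with the same vertices, allowing loops and multiple edges. It has $2m+k-2$ triangles, to which we assign angles as in Section 3.

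The edges at a hole cut its boundary into subpaths: one for each end of a bundle, and a trivial one for each end of an added edge. If there is no loop at the hole, these subpaths are sides, and Lemma 3.2 applies.

**Lemma 4.1.** *A reduced filling of a $k$-gon has $m\le75k$ holes, and has none if $k\le3$. For $k\ge3$, the images of the three relators of any triangle have a common vertex.*

*Proof.* An innermost loop would enclose $m'\ge1$ holes without loops, and $2m'-1$ triangles. The angles at those holes sum to more than $2\pi m'$, which is impossible. So there are no loops.

Two edges with the same endpoints would enclose $m'\ge1$ holes and $2m'$ triangles, which is impossible for the same reason. Applying these remarks to the boundary edges gives $m=0$ when $k\le2$.

Let $k\ge3$, and let $\Theta$ be the total angle at the boundary vertices. Summing all angles gives
$$m\pi/75+\Theta\le(k-2)\pi .$$
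In particular $m\le75k$.

Suppose that $k=3$ and $m\ge1$. Then $\Theta<\pi$, so there are at most six corners at boundary vertices. The three triangles on the boundary edges already supply six. They must therefore share their third vertex, which has degree three. This contradicts Lemma 3.2.

By the case $k=1$, no circle in the preimage of the midpoints encloses a hole. So these circles can be removed. Each component of the complement of the strands then maps into the open star of a single vertex of $X$. The vertex obtained in this way from a triangle lies on all three of its relators. ∎

**Proposition 4.2.**

1. *Relators are embedded, so they may be identified with subgraphs of $X$.*
2. *The intersection of two distinct relators is empty or a tree.*
3. *Three pairwise intersecting relators have a common vertex.*
4. *If $g$ stabilizes a relator, then $g^n=1$.*
5. *With $Z_A=H_1(A)$, the family of relators is $C_0$-admissible for an absolute constant $C_0$.*

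*Proof.* (1) A path in a component with closed image is a $1$-gon. After reduction there are no holes. The path is then reduced and null-homotopic in $X$, hence trivial. So its endpoints were equal.

(2) Two common vertices give a $2$-gon. After reduction there are no holes, so $\omega_2=\omega_1^{-1}$. Thus the intersection is connected. A cycle in it would be a single side, contrary to Lemma 3.2.

(3) Apply Lemma 4.1 with $k=3$.

(4) Suppose that $g\neq1$ and $gA=A$. Let $v$ be the cyclic reduction of the label of a path in $A$ from a vertex $o$ to $go$. All powers of $v$ are read on $A$, and $g$ is conjugate to $v$. Apply Lemma 3.1(4).

(5) Given a filling, let $b_A$ be the sum of its boundary paths that are lifted to $A$, with the boundary orientation. Then $\sum_Ab_A=0$, and reduction does not change any $b_A$.

*(A1).* The groups $H_1(A)$ clearly generate $H_1(X)$. Suppose that $\sum z_A=0$ with $z_A\in H_1(A)$. Represent each non-zero $z_A$ by a loop in $A$, joined to a base point. The product of these loops lies in the commutator subgroup of $\pi_1X$.

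Every commutator in $\pi_1X$ is a product of conjugates of relator loops occurring in inverse pairs. We therefore obtain a filling of a constant $1$-gon with $b_A=-z_A$ for all $A$. Reduction leaves no holes and a constant path. Hence every $z_A$ is zero.

*(A2).* Let $z=\omega_1\cdots\omega_k$, where $\omega_j$ is a segment in $A_j$. For any filling, (A1) gives
$$z_A=\sum_{j:\,A_j=A}\omega_j-b_A .$$
Compute $b_A$ after reduction. At most $k+m\le76k$ relators are involved.

The chain $b_A$ is a sum of paths lying at the ends of bundles, and there are at most $3m+2k\le227k$ bundles. If both ends of a bundle are lifted to $A$, their contributions cancel. Otherwise a contribution is a reduced path in one of the trees of (2), so it uses no edge twice. Hence the coefficients of $z_A$ have absolute value at most $228k$.

*(A3).* Consider the graph whose vertices are the relators, two being adjacent when they meet. A closed path of length $k\ge3$ in this graph gives a $k$-gon. By Lemma 4.1, the path can be filled with at most $151k$ triangles. So this graph is hyperbolic with an absolute constant [BH, III.H.2.9]. It is quasi-isometric to $\dot X$ with absolute constants.

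*(A4).* Let $g$ have infinite order. Suppose that $A$ contains $o_i=g^io$ for all $i$ in a set $J$ of nine integers. The relators $g^iA$ are distinct by (4).

Call a path in $A$ *shared* if it also lies in another translate of $A$. A closed path in $A$ made of at most six shared paths is null-homotopic. This follows from $C(7)$ if $A$ is old, and from Lemma 3.1(3) and $n\ge6p$ if $A$ is new.

Take distinct $i,j,l\in J$. We have $o_{i+j}\in g^iA\cap g^jA$, and similarly for the other two pairs. By (3), the three relators have a common vertex. By (2), we can join it to $o_{i+j}$ inside $g^iA\cap g^jA$. Let $a_{ij}=a_{ji}$ be the label of this path, and define $a_{jl}$ and $a_{li}$ likewise.

Translating by $g^{-l}$ shows that $u_{ij}=a_{li}^{-1}a_{lj}$ labels a path in $A$ from $o_i$ to $o_j$ made of two shared paths. As an element of the free group $F(S)$, it is therefore independent of $l$ and of all choices. In $F(S)$ we have
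$$u_{ij}u_{jl}u_{li}=1\qquad\text{and}\qquad u_{ij}u_{li}u_{jl}=1 .$$
The first word labels a closed path made of six shared paths. The second equation follows by substituting the definitions.

Hence $u_{li}$ commutes with $u_{lj}=u_{jl}^{-1}$. Fix $l$ and put $u_{ll}=1$. The nine elements $u_{li}$ are distinct and commute, so they are powers of a single element $v$. Thus $u_{ij}=v^a$ with $a\ge8$ for some $i\ne j$.

The reduced form of $v^a$ is read on $A$. By Lemma 3.1(4), applied to the cyclic reduction of $v$, the element $v$ has finite order in $G^+$. But $u_{ij}$ represents a conjugate of $g^{j-i}$, a contradiction. ∎

**Proof of Theorem C(3).** Apply this section to $\Gamma$ itself, with no new components. Use $P(p,1)$ in place of Lemma 3.1(4), and $p+1$ integers in place of nine. We find that the relators embed, have trivial stabilizers, and form a $\max(C_0,p)$-admissible family. By Lemma 2.2, $G$ is torsion-free. Now apply Theorem 2.1, (Q3) and (Q2). ∎

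## 5. Proof of Theorem A

By Theorem 2.1 and Proposition 4.2, $G^+$ acts acylindrically on the hyperbolic graph $\dot X$. All constants are independent of $\Gamma$, $p$ and $n$. Elements of infinite order are loxodromic and normalize no non-trivial finite subgroup. All other elements stabilize a relator, so they satisfy $g^n=1$. Let $n_0\ge3$ be a bound given by (Q1) for these constants.

**The group $G^+$ is not virtually cyclic.** If $\mathcal W=\emptyset$, this is a hypothesis. Otherwise let $P$ be a relator that is a copy of some $P_w$. Its stabilizer is cyclic of odd order $n$.

If $G^+$ were infinite and virtually cyclic, this stabilizer would lie in a finite normal subgroup. That contradicts Lemma 2.2.

If $G^+$ were finite, it would stabilize a relator by Lemma 2.2, and by uniqueness this relator would be $P$. Then $P$ would contain all vertices of $X$, and $|G^+|=n$. So $w$ would be a single letter. Each $s\in S$ labels an edge of an old relator $A$, and the ends of that edge would be joined inside $A\cap P$. Thus $s\in\langle w\rangle$ would hold already in $G$, making $G$ cyclic. This is also a contradiction.

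**Infiniteness and embedding.** By (Q3), either the action is non-elementary or it has bounded orbits. In the first case (Q1) applies. In the second, $G^+$ is an infinite group of exponent $n$, so it equals $G/G^n$.

In both cases $G/G^n$ is infinite, and distinct vertices of $X$ at distance at most $2$ in $\dot X$ remain distinct in the quotient. In particular, every component of $\Gamma$ embeds.

**Coarse embedding.** We follow [CG] and [Gr]. Suppose two copies of components in $\mathrm{Cay}(G/G^n,S)$ both contain $1$ and $g$. Lift them to relators through $1\in X$. The two lifts of $g$ are at distance at most $2$ in $\dot X$, so they coincide. By Proposition 4.2(2), the vertices $1$ and $g$ are joined inside the intersection of the two copies.

Fixing one finite copy containing $1$ and $g$ therefore bounds the distance from $1$ to $g$ inside every other such copy. Balls in the Cayley graph are finite. Hence distance within a component is bounded by a single function of distance in the Cayley graph. Since that graph is infinite, we can place the finite components successively far apart. This gives an embedding of $\Gamma$ that is also a coarse embedding. ∎

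## 6. Proof of Theorem B

Pride's example, discussed at the end of [CG], forces a collapse using relators that contain $n$-th powers. We spread each $n$-th power over several relators, and use the fact that the Klein bottle group collapses to a cyclic group in odd exponent.

Let $q=6$ in the $C'(1/6)$ case and $q=12$ in the $C(7)$ case. Thus $n<qp$. Put $\ell=2n$. We first work over a large alphabet.

### A Klein bottle

Take letters $t_i$ for $i\in\mathbb Z/2q$, and write $T[i,j]=t_it_{i+1}\cdots t_{j-1}$ for integers $i\le j$. For an offset $c$, the word $T[c,c+2qn]$ is an $n$-th power. Cut it into six words $u_0,\dots,u_5$ of equal length. Given words $x,y,z$, consider the relators
$$u_0\,x\,u_4^{-1}z^{-1}u_2\,y^{-1},\qquad u_1\,z\,u_3^{-1}y^{-1}u_5^{-1}x^{-1}.\tag{7}$$

**Claim.** *In a group of exponent $n$, the relations (7) imply $y=T[c,c+qn]$.*

Put $h_j=u_0\cdots u_{j-1}$, so that $h_6=1$. Put
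$$\xi=h_1xh_5^{-1},\qquad\eta=yh_3^{-1},\qquad\zeta=h_2zh_4^{-1}.$$
The relations become $\xi=\eta\zeta$ and $\xi=\zeta\eta^{-1}$. Thus $\zeta$ conjugates $\eta$ to its inverse. Since $\zeta$ has odd order, $\eta^2=1$. Since $\eta$ has odd order, $\eta=1$. This proves the claim.

Use (7) twice: with $c=0$ and $y=y_0$, and with $c=\ell-1$ and $y=y_1$. Each time, take for $x$ and $z$ positive words of length $\ell-1$ in distinct fresh letters. By the claim, the four relators imply in exponent $n$ that
$$y_0\beta=\alpha y_1,\qquad\text{where }\alpha=T[0,\ell-1],\quad\beta=T[qn,qn+\ell-1].\tag{8}$$

If $q=12$, we modify each of these relators. Cut it at the midpoints of its three factors $u_j^{\pm1}$, so that cyclically it reads $\omega_1\omega_2\omega_3$. Replace it by
$$e_1\omega_1e_2^{-1},\qquad e_2\omega_2e_3^{-1},\qquad e_3\omega_3e_1^{-1},$$
where $e_1,e_2,e_3$ are fresh letters. These imply the old relator, so (8) still follows.

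By *arcs* we mean the words $u_j$ when $q=6$, and their halves when $q=12$. The two offsets give $2q$ arcs, each of length $\ell$ and each used once. Their first letters are distinct: since $n$ is coprime to $6$, the offset $0$ gives all even residues modulo $2q$, and the offset $\ell-1$ gives all odd ones.

The *factors* of a relator are its arcs, its words $x,y,z$, and its letters $e_i$.

### A cube

Make one copy of this construction for each face of a cube, using disjoint alphabets. The words $y_0,y_1$ remain to be chosen.

On each face perpendicular to the $i$-th axis, consider the two edges parallel to the $(i+1)$-st axis, with indices modulo $3$. Label them in the positive direction by that face's words $\alpha$ and $\beta$. Every edge of the cube is labelled exactly once.

For each face, let $y_0,y_1$ be the labels of its other two edges, read so that (8) is the boundary relation of the face. These words have length $\ell-1$.

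The resulting relators have the following property.

$(*)$ *A word occurring at two different positions in the cyclic relators and their inverses lies inside one factor, and has length at most $\ell-1$.*

To see this, consider a two-letter word crossing from one factor to the next. It determines the copy of $x$, $y$, $z$ or $e_i$ involved. For $y$, this is because two adjacent faces share only one edge. The sign of the letter determines the end of that factor. The two relators containing the factor continue differently at that end, by inspection of (7) and its subdivision. So the two-letter word occurs only once. Finally, the only factors of length $\ell$ are the arcs, and these are all different.

### Passing to two generators

Take two disjoint copies of the cube construction. The total alphabet has $O(n)$ letters. Choose a sufficiently long positive de Bruijn word in $a,b$, in which no subword of length $\mu=O(\log n)$ occurs twice. Cut from it disjoint *blocks* of length $n$, one for each letter, and substitute the blocks for the letters.

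In one face of the first cube, replace $y_0$ by $ay_0$ in both relators containing it. In one face of the second cube, replace $y_0$ by $by_0$ in the same way. Cyclically reduce all relators, and let $G$ be the resulting group on $a,b$.

**The quotient $G/G^n$ is trivial.** In it, all six face relations of each cube hold, one of them in modified form. The five unmodified relations imply the unmodified sixth. Comparing the two forms gives $a=1$ and $b=1$.

**Small cancellation.** Cancellation occurs only between factors, and removes $O(\log n)$ letters from each relator. Any $\mu$ consecutive letters inside a block determine the block, its sign, and their position in it. So two occurrences of a word run through the same sequence of blocks at the same places, apart from $O(\log n)$ letters at the ends. By $(*)$ we obtain:

$(**)$ *A word occurring at two different positions lies, apart from $O(\log n)$ letters at its ends, in at most $\ell-1$ consecutive blocks of one factor.*

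In particular, for large $n$ no relator is a proper power.

If $q=6$, each relator has length $(6\ell-3)n+O(\log n)$. Each piece has length at most $(\ell-1)n+O(\log n)$. So $C'(1/6)$ holds for large $n$.

If $q=12$, each relator has five factors, two of which are arcs. Mark the middle of the first block and of the last block of each arc, and the middle of each other factor. By $(**)$, no piece contains two of these seven marks. So $C(7)$ holds.

**No $p$-th powers.** Suppose that $v^p$ occurs in a cyclic relator. It contains two copies of $v^{p-1}$, which overlap in at least $p-2>n/q-2$ letters. By $(**)$, for large $n$ they lie in the same factor, up to $O(\log n)$ letters. Hence
$$p|v|\le\ell n+O(\log n).$$
The shift $|v|$ is the distance between two copies of one block in that factor, so $|v|\ge2qn$. Since $qp\ge n+1$, this gives $p|v|\ge(\ell+2)n$. For large $n$ this is a contradiction.

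**The group is not cyclic.** By the proof of Theorem C(3), $G$ is torsion-free and its relators embed in its Cayley graph, so $G\ne1$. Since $G=G^n$, it is not infinite cyclic either. ∎
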